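\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\def\GG{{\mathfrak G}}
\def\LL{{\mathfrak L}}
\def\bb{{\mathfrak b}}
\def\kk{{\Bbbk}}
\def\NN{{\mathbb N}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\VV{{\mathcal V}}
\def\rp{{\mathcal{RP}}}
\def\xx{{\mathbf x}}
\def\zz{{\mathbf z}}
\def\opi{\overline{\pi}}
\def\oA{\overline{A}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Linear syzygies and coefficients of Grothendieck polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

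\begin{abstract}
Each column of the Rothe diagram of a permutation $w$ selects a set of
columns of a generic upper triangular matrix, and hence an ideal of
maximal minors. The minimal generators of the product $J_w$ of these
ideals are counted by the Schubert polynomial of $w$. We prove that
$J_w$ has a linear resolution over every field, and that its
multigraded Betti numbers are, up to sign, the coefficients of the
Grothendieck polynomial of $w$. Every homogeneous component of a
Grothendieck polynomial is therefore the character of a natural
representation of the Borel group. The theorem holds for any subset of
the Rothe columns, and so it also realizes Lascoux polynomials by the
syzygies of dual Demazure modules.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The coefficients of Schubert polynomials count reduced pipe dreams,
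which mitosis generates by induction on weak order \cite{KM05,Mil}. By
a theorem of Kra\'skiewicz and Pragacz \cite{KP}, announced in 1987,
they are also weight multiplicities in a representation of the Borel
group, now called the Schubert module. A Schubert polynomial is the
lowest homogeneous component of a Grothendieck polynomial $\GG_w$
\cite{LS}, its counterpart in $K$-theory. The pipe dream formula was
extended to $\GG_w$ long ago \cite{FK}. More recently, Magyar's
character formula for Schubert modules \cite{Mag} was extended to an
operator formula for $\GG_w$ \cite{MSS}. To our knowledge, the modules
themselves have had no such extension.

This paper shows that the missing modules are syzygies. The dual of the
Schubert module is a space of polynomials, spanned by products of
minors. Let $J_w$ be the ideal that it generates. We prove
(Theorem~\ref{thm:main} and Corollary~\ref{cor:groth}) that
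\begin{quote}
\emph{the minimal free resolution of $J_w$ is linear, and the character
of the generators of its $r^{\rm th}$ free module is $(-1)^r$ times the
component of $\GG_w$ of degree $\length(w)+r$.}
\end{quote}
The case $r=0$ is the theorem of Kra\'skiewicz and Pragacz, which the
proof does not assume. The same argument applies when Schubert modules
are replaced by Demazure modules and Grothendieck polynomials by
Lascoux polynomials (Corollary~\ref{cor:lascoux}). Apart from the
definitions, the proof uses only the Koszul complex and the
representation theory of $\GL_2$.

The closest earlier results are of two kinds. Knutson and Miller
interpreted the coefficients of $\GG_w$ as Betti numbers of a squarefree
monomial ideal, the one generated by reduced pipe dreams
\cite{KM04,KM05}. That ideal carries an action of a torus but not of
the Borel group. In commutative algebra, linear resolutions are known
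for ideals of maximal minors \cite{EN}, for their powers \cite{ABW},
and for products of such ideals attached to nested sets of rows
\cite{BBC,BC}. The sets that occur in a Rothe diagram are usually not
nested. Corollary~\ref{cor:stable} recovers the linearity theorems of
\cite{EN,ABW,BBC}, and identifies the Betti numbers there as
coefficients of stable Grothendieck polynomials.

The proof traps the Hilbert series of $J_w$ between two bounds. The
upper bound comes from applying Demazure operators to Hilbert series,
as in \cite{KM05}, along a path in weak order of the kind called
poptotic in \cite{Mil}. The lower bound comes from products of minors
indexed by pipe dreams, in the spirit of \cite{FGRS}. A Yang--Baxter
argument (compare \cite{FK,BSW,Can}) shows that the bounds agree. The
main new device is a way of comparing monomials, the \emph{record},
that depends on a pipe dream and is not a term order. It proves the
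lower bound, and it also controls a matching on the Koszul complex of
the sort used in algebraic Morse theory \cite{Sk}.

Section~\ref{sec:ideals} defines the ideals. Section~\ref{sec:sort}
reads pipe dreams as runs of bubble sort and derives a recursion for
their generating function. Sections~\ref{sec:upper}
and~\ref{sec:records} prove the two bounds, which are combined in
Section~\ref{sec:thm}. Section~\ref{sec:modules} draws some
consequences and ends with a question.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ideals of minors}\label{sec:ideals}

Write $[n]=\{1,\ldots,n\}$. Let $s_i\in S_n$ exchange $i$ and $i+1$,
and let $w_0=n\cdots21$.

\begin{defn}[\cite{LS,Las}]\label{defn:groth}
For a polynomial or power series $g$ in $x_1,\ldots,x_n$, set
\[
  \partial_i g=\frac{g-s_ig}{x_i-x_{i+1}}
  \qquad\text{and}\qquad
  \opi_i g=\partial_i\bigl(x_i(1-x_{i+1})g\bigr).
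\]
The \textbf{Grothendieck polynomials} are determined by
$\GG_{w_0}=\prod_i x_i^{n-i}$ and
\[
  \GG_{ws_i}=\partial_i\bigl((1-x_{i+1})\GG_w\bigr)
  \qquad\text{if } w(i)>w(i+1).
\]
The \textbf{Lascoux polynomial} $\LL_\alpha$ of $\alpha\in\NN^n$ equals
$\xx^\alpha$ if $\alpha$ is weakly decreasing, and satisfies
$\LL_\alpha=\opi_i\LL_{s_i\alpha}$ if $\alpha_i<\alpha_{i+1}$.
\end{defn}

Fix a field $\kk$. Let $Z=(z_{ia})$ be the generic upper triangular
$n\times n$ matrix, so $z_{ia}=0$ for $i>a$, and let
$R=\kk[z_{ia}\mid i\le a]$. Grade $R$ by $\NN^n$, giving $z_{ia}$ the
weight $x_i$. The Hilbert series of a graded vector space $M$ is
$H(M)=\sum_\mu(\dim M_\mu)\xx^\mu$. For instance,
$H(R)=\prod_{i\le a}(1-x_i)^{-1}$. Inequalities between power series
are meant coefficientwise.

\begin{defn}\label{defn:ideal}
For $C\subseteq[n]$, let $I_C\subseteq R$ be the ideal generated by the
minors of $Z$ of size $|C|$ that use the columns in $C$. In particular,
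$I_\varnothing=R$. The $j^{\rm th}$ \textbf{Rothe column} of $w\in S_n$
is
\[
  C_j(w)=\{a\mid a<w^{-1}(j)\text{ and }w(a)>j\}.
\]
For $\Theta\subseteq[n]$ define
\[
  J_{w,\Theta}=\prod_{j\in\Theta}I_{C_j(w)},
  \qquad\text{and set}\qquad J_w=J_{w,[n]}.
\]
\end{defn}

The ideal $J_{w,\Theta}$ is generated in the single total degree
$d=\sum_{j\in\Theta}|C_j(w)|$. It is stable under the group $B$ of
invertible upper triangular matrices, acting on $Z$ by left
multiplication. For $\Theta=[n]$ we have $d=\length(w)$, and the
degree~$d$ part of $J_w$ is the dual of the Schubert module.

\begin{example}\label{ex:ideal}
The nonempty Rothe columns of $w=1432$ are $C_2=\{2,3\}$ and
$C_3=\{2\}$. With $\Delta=z_{12}z_{23}-z_{22}z_{13}$,
\[
  J_w=(z_{12},z_{22})\cdot(\Delta,\;z_{12}z_{33},\;z_{22}z_{33}).
\]
This ideal has Betti numbers $5,5,1$. Their multidegrees can be read
off from
\begin{align*}
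  \GG_{1432}={}&(x_1^2x_2+x_1^2x_3+x_1x_2x_3+x_1x_2^2+x_2^2x_3)\\
  &-(2x_1^2x_2x_3+x_1^2x_2^2+2x_1x_2^2x_3)+x_1^2x_2^2x_3.
\end{align*}
\end{example}

Our inductions descend from $w_0$ in weak order by steps of the
following kind.

\begin{lemma}\label{lemma:step}
Let $v\neq w_0$, and let $i$ be its first ascent, so that
$v(1)>\cdots>v(i)<v(i+1)$. Put $w=vs_i$.
\begin{enumerate}
\item If $j<v(i)$, then $C_j(v)=C_j(w)\supseteq[i+1]$.
\item If $j=v(i)$, then $C_j(v)=[i-1]$ and $C_j(w)=[i]$.
\item If $j>v(i)$, then $i\notin C_j(v)$ and $C_j(w)=s_iC_j(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
This follows from Definition~\ref{defn:ideal}, since $v(i)=w(i+1)$ is
the smallest of the first $i+1$ values of both $v$ and $w$.
\end{proof}

In the situation of Lemma~\ref{lemma:step}, given $\Theta$, we write
\begin{equation}\label{eq:kappa}
  \kappa=\#\{j\in\Theta\mid j<v(i)\}
  \qquad\text{and}\qquad
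  \theta=\#\bigl(\Theta\cap\{v(i)\}\bigr).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Pipe dreams and sorting}\label{sec:sort}

Fix $w$ and $\Theta$. Call a letter $b\in[n]$ \textbf{heavy} if
$w(b)\in\Theta$, and \textbf{light} otherwise. A reader interested only
in $J_w$ may assume that all letters are heavy.

\begin{defn}\label{defn:sort}
A \textbf{comparison} at position $p$ in a word with distinct letters
involves the letter $b$ in position $p$ and the letter $a$ in position
$p+1$. The letter $a$ is called the \textbf{runner}.
\begin{itemize}
\item If $a>b$, nothing moves.
\item If $a<b$ and $b$ is light, the letters are swapped.
\item If $a<b$ and $b$ is heavy, there is a choice. Either the letters
are swapped, which is a \textbf{heavy swap}, or nothing moves, and then
$a$ \textbf{declines}.
\end{itemize}
In a swap we say that $a$ \textbf{passes} $b$. In all cases, the letter
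that ends up in position $p+1$ is \textbf{left behind}. A
\textbf{sweep} of a word of length $L$ consists of comparisons at
positions $L-1,\ldots,2,1$, in that order.

A \textbf{sorting} starts with the word $w^{-1}(1)\cdots w^{-1}(n)$ and
performs $n$ sweeps. The $i^{\rm th}$ sweep is required to end with the
letter $i$ in first position, and this letter is then erased. Let
$\rp(w,\Theta)$ be the set of sortings.
\end{defn}

Placing a cross at $(i,p)$ whenever sweep $i$ swaps at position $p$
identifies $\rp(w,[n])$ with the set of reduced pipe dreams for $w$.
The letters are the pipes, named by the rows in which they enter, and
the runner is the pipe traveling horizontally. We shall work only with
sortings.

A letter that has been left behind is not compared again during that
sweep. In particular, a letter declines at most once per sweep, and is
passed at most once per sweep.

\begin{defn}\label{defn:free}
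Let $D\in\rp(w,\Theta)$. Let $\zz^D$ be the monomial with one factor
$z_{ia}$ for each heavy swap made by runner $a$ in sweep $i$, and let
$\xx^D$ be its weight. The variable $z_{ia}$ is \textbf{bound} for $D$
if $a$ declines in sweep $i$. All other variables of $R$ are
\textbf{free} for $D$. Set
\[
  \GG_{w,\Theta}=\sum_{D\in\rp(w,\Theta)}\xx^D
  \prod_{z_{ia}\text{ bound for }D}(1-x_i).
\]
\end{defn}

Thus in sweep $i$ a heavy swap has weight $x_i$, and declining has
weight $1-x_i$.

\begin{example}\label{ex:sort}
For $w=1432$ and $\Theta=[4]$ there are five sortings. The last row of
the table shows the polynomials $f_D$ of Definition~\ref{defn:label},
below.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
\zz^D & z_{12}^2z_{23} & z_{12}^2z_{33} & z_{12}z_{22}z_{33}
      & z_{13}z_{22}^2 & z_{22}^2z_{33}\\\hline
\text{bound} & \text{none} & z_{23} & z_{12} & z_{12} & z_{12},\,z_{13}\\
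f_D & z_{12}\Delta & z_{12}^2z_{33} & z_{12}z_{22}z_{33}
      & -z_{22}\Delta & z_{22}^2z_{33}
\end{array}
\]
\end{example}

The recursion for $\GG_{w,\Theta}$ rests on a lemma about two
consecutive sweeps, with variables $x=x_i$ and $y=x_{i+1}$. Put
$(\sigma_b,\tau_b)=(x,y)$ if $b$ is heavy and
$(\sigma_b,\tau_b)=(1,1)$ if $b$ is light. A comparison at position $p$
in the first sweep is the $\ZZ[x,y]$-linear operator $X_p$ that acts on
positions $p$ and $p+1$ of a word by
\[
  ab\mapsto ab,\qquad ba\mapsto\sigma_b\,ab+(1-\sigma_b)\,ba
  \qquad(a<b).
\]
Define $Y_p$ in the same way, using $\tau_b$.

\begin{lemma}\label{lemma:two}
Let $\beta$ be a word of length $L\ge2$ with smallest letter $f$, and
put
\[
  \xi=Y_2\cdots Y_{L-1}\,X_1\cdots X_{L-1}\,\beta.
\]
Let $P$ and $Q$ be the sums of the terms beginning with $f$ in $\xi$
and in $Y_1\xi$, respectively. Then $Q=\opi_iP$, where $\opi_i$ acts on
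the coefficients.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the ring of symmetric polynomials in $x$ and $y$. Put
$\gamma_b=1-x$ for heavy $b$ and $\gamma_b=(1-x)y$ for light $b$. Let
$\VV_p$ be the $\Lambda$-span of all elements
\begin{equation}\label{eq:gens}
  \cdots ab\cdots
  \qquad\text{and}\qquad
  \gamma_b\,(\cdots ba\cdots\,-\,\cdots ab\cdots)
  \qquad(a<b),
\end{equation}
where the displayed letters occupy positions $p$ and $p+1$. For each
$b$, the polynomials $\sigma_b\tau_b$, $\gamma_b(1-\tau_b)$, and
$(1-\sigma_b)/\gamma_b$ lie in $\Lambda$. The last of these facts shows
that
\[
  N(a,b)=\sigma_b\,ab+(1-\sigma_b)\,ba\qquad(a<b),
\]
placed in positions $p$ and $p+1$, lies in $\VV_p$. Hence
$X_{L-1}\beta\in\VV_{L-1}$.

We claim that $T=Y_{p+1}X_p$ maps $\VV_{p+1}$ into $\VV_p$. Only
positions $p,p+1,p+2$ matter. Let $c$ be the letter in position $p$,
and let $a<b$. For generators of the first kind,
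\[
  T(cab)=\begin{cases}
  cab & \text{if }c<a,\\
  N(a,c)\,b & \text{if }a<c<b,\\
  N(a,c)\,b+\sigma_c\tau_c\,(abc-acb) & \text{if }b<c,
  \end{cases}
\]
and each of these lies in $\VV_p$. For generators of the second kind,
put $E=T(cba-cab)$. We must show that $\gamma_bE\in\VV_p$.

If $c<a$, then $E=(1-\tau_b)(cba-cab)$, and the assertion follows from
$\gamma_b(1-\tau_b)\in\Lambda$. If $a<c<b$, then
\[
  E=(1-\tau_b)(cba-acb)+(\sigma_c+\tau_b-1)(cab-acb).
\]
The quotient $\gamma_b(\sigma_c+\tau_b-1)/\gamma_c$ equals $1$ if $c$
is light, $xy$ if only $c$ is heavy, and $x+y-1$ if both $b$ and $c$
are heavy. It is always symmetric, so $\gamma_bE\in\VV_p$. If $b<c$,
then
\[
  E=\sigma_c\tau_c(bac-abc)+\sigma_c(1-\tau_c)(bca-acb)
    +(1-\sigma_c)(1-\tau_b)(cba-cab).
\]
The first term times $\gamma_b$ lies in $\VV_p$. The other two terms
vanish if $c$ is light. If $c$ is heavy, their sum times $\gamma_b$ is
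\[
  xy(1-x)(1-y)(bca-acb)
  \quad\text{or}\quad
  (1-x)(1-y)\bigl(N(b,c)\,a-N(a,c)\,b\bigr),
\]
according as $b$ is light or heavy. This proves the claim.

Operators on disjoint positions commute, so
\[
  \xi=(Y_2X_1)(Y_3X_2)\cdots(Y_{L-1}X_{L-2})X_{L-1}\beta
\]
lies in $\VV_1$. Since $\opi_i$ is $\Lambda$-linear, it remains to
check $Q=\opi_iP$ when $\xi$ is replaced by a generator
\eqref{eq:gens} of $\VV_1$. A generator of the first kind is fixed by
$Y_1$, and $\opi_i1=1$. For a generator of the second kind, $P=Q=0$
unless $a=f$. When $a=f$, the required identity is
$\opi_i\gamma_b=\gamma_b(1-\tau_b)$. It holds because
$\opi_i(1-x)=(1-x)(1-y)$ and $\opi_i((1-x)y)=0$.
\end{proof}

\begin{prop}\label{prop:recursion}
We have $\GG_{w_0,\Theta}=\prod_{j\in\Theta}x_1\cdots x_{n-j}$. For
$v$, $i$, and $w$ as in Lemma~\ref{lemma:step},
\[
  \GG_{v,\Theta}=\opi_i\bigl(x_i^{-\theta}\,\GG_{w,\Theta}\bigr).
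\]
In particular, $\GG_{w,[n]}=\GG_w$ for all $w\in S_n$.
\end{prop}

\begin{proof}
The only sorting for $w_0$ swaps at every comparison, which gives the
first formula.

The initial words for $v$ and $w$ differ only in the names of two
letters. Call them $e$ and $f$, where $e$ is in position $v(i)$ and $f$
is to its right, in position $v(i+1)$. Thus $(e,f)=(i,i+1)$ for $v$,
and $(e,f)=(i+1,i)$ for $w$. Let $\eta$ be the part of the word to the
left of $e$. All of its letters exceed $i+1$, and $\kappa$ of them are
heavy.

The letters $1,\ldots,i-1$ start to the right of $e$. By induction on
$k<i$, the only comparison involving $e$ in sweep $k$ is the one in
which $k$ passes $e$, and then $k$ passes every letter of $\eta$. So
$e$ and $f$ are never compared in the first $i-1$ sweeps. These sweeps
can therefore be carried out in the same ways, with the same weights,
for $v$ and for $w$. They lead to words $\eta\,e\,\beta$ in which $f$
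is the smallest letter of $\beta$. Fix one such word, and take $P$ and
$Q$ from Lemma~\ref{lemma:two}. If $\beta=f$, set $P=Q=f$. Let $P'$ and
$Q'$ be obtained by deleting the initial $f$ from every term.

For $v$, sweep $i$ sweeps $\beta$, and then $e$ passes $\eta$. Sweep
$i+1$ sweeps the rearranged $\beta$ and must bring $f$ to its front,
and then $f$ passes $\eta$. The weighted sum of the outcomes is
$(x_ix_{i+1})^\kappa\,\eta\,Q'$.

For $w$, sweep $i$ sweeps $\beta$ and must bring $f$ to its front, and
then $f$ passes $e$ and $\eta$. Sweep $i+1$ sweeps the rest of
$\beta$, and then $e$ passes $\eta$. The weighted sum of the outcomes
is $x_i^\theta(x_ix_{i+1})^\kappa\,\eta\,P'$.

The later sweeps obey the same rules for $v$ and $w$, and no sweep
other than $i$ and $i+1$ involves $x_i$ or $x_{i+1}$. The recursion now
follows from $Q=\opi_iP$. For $\Theta=[n]$ we have $\theta=1$, and it
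becomes the recursion in Definition~\ref{defn:groth}.
\end{proof}

For $\Theta=[n]$, Proposition~\ref{prop:recursion} is the pipe dream
formula of Fomin and Kirillov \cite{FK}, with the terms grouped by
reduced pipe dreams as in \cite{KM04}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Demazure inequality}\label{sec:upper}

In this section $\kk$ has characteristic zero. Fix $i<n$, and let
$S\subset R$ be the polynomial ring on the entries of $Z$ outside
column $i$. Each remaining column has variables in both of rows $i$
and $i+1$, or in neither. Hence $\GL_2(\kk)$ acts on $S$ by mixing
these two rows, and $H(S)$ is symmetric in $x_i$ and $x_{i+1}$. Put
$\zeta=z_{i+1,i+1}$.

\begin{lemma}\label{lemma:gl2}
If $A\subseteq S$ is a graded $\GL_2$-stable subspace, and $\oA$ is its
image in $S/\zeta S$, then $H(A)\le\partial_i\bigl(x_iH(\oA)\bigr)$.
\end{lemma}

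\begin{proof}
The lowering operator
$F=\sum_{a>i}z_{i+1,a}\,\partial/\partial z_{ia}$ is a derivation that
kills $\zeta$, so it acts on $\oA$. Consider $\mu\in\NN^n$ with
$k=\mu_i-\mu_{i+1}\ge0$, and define $\mu^*$ by
$\xx^{\mu^*}=\xx^\mu(x_{i+1}/x_i)^{k+1}$. The polynomial
$\chi_\mu=\partial_i(x_i\xx^\mu)$ is the character of the irreducible
$\GL_2$-module of highest weight $\mu$. Moreover
$\partial_i(x_i\xx^{\mu^*})=-\chi_\mu$, and $\partial_i(x_i\xx^\nu)=0$
if $\nu_{i+1}=\nu_i+1$. Therefore
\[
  \partial_i\bigl(x_iH(\oA)\bigr)
  =\sum_{\mu_i\ge\mu_{i+1}}
   \bigl(\dim\oA_\mu-\dim\oA_{\mu^*}\bigr)\chi_\mu .
\]

By complete reducibility, $F^{k+1}\colon A_\mu\to A_{\mu^*}$ is
surjective, its kernel $U_\mu$ is the space of highest weight vectors
of degree $\mu$, and $H(A)=\sum(\dim U_\mu)\chi_\mu$. The induced map
$\oA_\mu\to\oA_{\mu^*}$ is also surjective, and $U_\mu$ maps into its
kernel. So it is enough to show that $U_\mu\cap\zeta S=0$.

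Let $g$ lie in this intersection. The $\GL_2$-module generated by $g$
is spanned by $g,Fg,F^2g,\ldots$, all of which are divisible by
$\zeta$. Hence $g$ is divisible by every $\GL_2$-translate of $\zeta$.
These include infinitely many pairwise nonproportional linear forms, so
$g=0$.
\end{proof}

\begin{prop}\label{prop:upper}
Let $v$, $i$, and $w$ be as in Lemma~\ref{lemma:step}. If
$H(J_{w,\Theta})=\GG_{w,\Theta}H(R)$, then
$H(J_{v,\Theta})\le\GG_{v,\Theta}H(R)$.
\end{prop}

\begin{proof}
If $C\supseteq[i+1]$, then each nonzero minor with column set $C$ is
$z_{11}\cdots z_{i+1,i+1}$ times a minor whose row and column indices
all exceed $i+1$. For $j<v(i)$, let $A_j\subseteq S$ be the ideal
generated by the minors with column set $C_j(v)$, each divided by
$z_{ii}\zeta$. For $j\ge v(i)$, let $A_j\subseteq S$ be generated by
the minors with column set $C_j(v)$. Lemma~\ref{lemma:step} guarantees
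that these generators lie in $S$. The generators of the first kind are
fixed by $\GL_2$, and the span of all minors with a given column set is
stable under row operations. So $A=\prod_{j\in\Theta}A_j$ is
$\GL_2$-stable.

Let $\psi\colon S\to R$ substitute column $i$ of $Z$ for column $i+1$.
Its kernel is $\zeta S$, and $R$ is a polynomial ring over its image.
By Lemma~\ref{lemma:step} and \eqref{eq:kappa},
\begin{equation}\label{eq:factor}
  J_{v,\Theta}=(z_{ii}\zeta)^\kappa\,AR
  \qquad\text{and}\qquad
  J_{w,\Theta}=z_{ii}^\theta\,(z_{ii}\zeta)^\kappa\,\psi(A)R .
\end{equation}
Since $H(S/\zeta S)=(1-x_{i+1})H(S)$, the hypothesis says that
\[
  x_i^{-\theta}\,\GG_{w,\Theta}
  =\frac{(x_ix_{i+1})^\kappa\,H(\oA)}{(1-x_{i+1})H(S)} .
\]
Proposition~\ref{prop:recursion} then gives
\[
  \GG_{v,\Theta}H(R)
  =(x_ix_{i+1})^\kappa\,\partial_i\bigl(x_iH(\oA)\bigr)\frac{H(R)}{H(S)} .
\]
The series $H(R)/H(S)$ has nonnegative coefficients. By
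Lemma~\ref{lemma:gl2}, the right side is at least
$(x_ix_{i+1})^\kappa H(A)H(R)/H(S)$, which equals $H(J_{v,\Theta})$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Records}\label{sec:records}

The field is again arbitrary, and $w$ and $\Theta$ are fixed. For a
sorting $D$, let $\cone(D)$ be the set of monomials $\zz^Dq$, where $q$
is a monomial in the variables that are free for $D$.

\begin{lemma}\label{lemma:cone}
Let $M\in\cone(D)$. Suppose that runner $a$ has a choice in sweep $i$
of $D$, having made $k$ heavy swaps so far in this sweep. Then it swaps
if and only if $z_{ia}^{k+1}$ divides $M$. Consequently the cones of
distinct sortings are disjoint, and the weights of all the monomials in
their union sum to $\GG_{w,\Theta}H(R)$.
\end{lemma}

\begin{proof}
If $a$ swaps, then $z_{ia}^{k+1}$ divides $\zz^D$. If it declines, then
$z_{ia}$ is bound, and its exponent in $M$ is exactly $k$. So $M$
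determines all the choices made in $D$, one after another. The weights
of the monomials in $\cone(D)$ sum to
$\xx^D H(R)\prod_{z_{ia}\text{ bound}}(1-x_i)$.
\end{proof}

In any sorting, a letter $b$ is passed exactly once by each smaller
letter that starts to its right, and by no other letter. These smaller
letters form the set $C_{w(b)}(w)$, and they pass $b$ in distinct
sweeps.

\begin{defn}\label{defn:label}
Let $D$ be a sorting. For each heavy letter $b$, take the minor of $Z$
whose columns are indexed by $C_{w(b)}(w)$ and whose rows are indexed
by the sweeps in which $b$ is passed. Let $f_D\in J_{w,\Theta}$ be the
product of these minors.

A \textbf{labeling} of $D$ assigns a letter to each heavy swap, so that
for each heavy $b$ the swaps in which $b$ is passed are labeled
bijectively by $C_{w(b)}(w)$, and all labels in sweep $i$ are at least
$i$. The \textbf{monomial} of a labeling has one factor $z_{ia}$ for
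each label $a$ in sweep $i$. The \textbf{standard} labeling assigns to
each heavy swap its runner; its monomial is $\zz^D$.
\end{defn}

Expanding the minors writes $f_D$ as a signed sum of the monomials of
all labelings of $D$. We choose the sign of $f_D$ so that the standard
labeling contributes $+\zz^D$.

In general no term order makes every $\zz^D$ the leading term of $f_D$:
in Example~\ref{ex:sort}, the two sortings that involve $\Delta$ select
different terms of it. The following comparison serves instead.

\begin{defn}\label{defn:record}
The \textbf{record} $\rec(D,M)$ of a sorting $D$ and an arbitrary
monomial $M$ is the sequence of $2\binom n2$ integers obtained as
follows. Run through the comparisons of $D$ in chronological order. For
a comparison in sweep $i$, write down
\begin{enumerate}
\item the number $1$ if it is a swap, and $0$ otherwise; and then
\item the exponent of $z_{ic}$ in $M$, where $c$ is the letter left
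behind.
\end{enumerate}
Records are ordered lexicographically.
\end{defn}

\begin{lemma}\label{lemma:record}
Let $D$ and $D'$ be sortings, and let $M$ be the monomial of a labeling
of $D$. Assume that some multiple of $M$ lies in $\cone(D')$. Then
\[
  \rec(D',Mq)\ \ge\ \rec(D,\zz^Dq)
\]
for every monomial $q$. If equality holds, then $D'=D$ and the labeling
is standard.
\end{lemma}

\begin{proof}
Suppose that the records agree at all comparisons before a given one,
which occurs in sweep $i$. We prove the following by induction.
\begin{enumerate}
\item[(a)] The sortings $D$ and $D'$ have agreed so far.
\item[(b)] All earlier heavy swaps of $D$ carry their standard labels.
\item[(c)] No heavy swap of $D$ in sweep $i$, from the given comparison
onward, is labeled by a letter already left behind in this sweep.
\end{enumerate}
These hold at the first comparison, and (c) is vacuous at the start of
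each sweep. Assume them at the given comparison, where the runner $a$
meets the letter $b$.

Suppose that $D$ makes a heavy swap here. By (b), the letters that
passed $b$ earlier have been used to label those earlier swaps. So the
present label is an element of $C_{w(b)}(w)$ that is still to the right
of $b$. Every letter to the right of $b$, other than $a$, has been left
behind in this sweep. By (c) the label is therefore $a$, which is
standard. If $a$ has made $k$ earlier heavy swaps in this sweep, it
follows from (b) that $z_{ia}^{k+1}$ divides $M$. Hence $D'$ also swaps
here, by Lemma~\ref{lemma:cone}. If $D$ makes a swap that is not heavy,
then $D'$ must make it too.

Thus the first entry written for $D'$ at this comparison is at least
the one written for $D$. If it is larger, we are done. Otherwise $D$
and $D'$ leave behind the same letter $c$. All heavy swaps of $D$ with
runner $c$ in sweep $i$ have now occurred, and they carry standard
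labels. So the exponent of $z_{ic}$ in $M$ exceeds its exponent in
$\zz^D$ by the number of later heavy swaps in sweep $i$ that are
labeled $c$. If this number is positive, then the second entry is
larger for $D'$, and we are done. If it is zero, then the second
entries agree, and (a), (b), and (c) continue to hold.

If the records agree throughout, then (a) and (b) give the last
assertion.
\end{proof}

Taking $D'=D$ and $M=\zz^D$ shows that only the standard labeling has
monomial $\zz^D$. Thus $\zz^D$ has coefficient $1$ in $f_D$.

\begin{prop}\label{prop:lower}
The polynomials $f_Dq$, where $D\in\rp(w,\Theta)$ and $q$ is a monomial
in the free variables of $D$, are linearly independent. Hence
$H(J_{w,\Theta})\ge\GG_{w,\Theta}H(R)$.
\end{prop}

\begin{proof}
Attach to the pair $(D,q)$ the record $\rec(D,\zz^Dq)$. Suppose that
$(D',q')$ is a different pair, and that $\zz^{D'}q'$ occurs in $f_Dq$.
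Then $\zz^{D'}q'=Mq$, where $M$ is the monomial of a labeling of $D$.
By Lemma~\ref{lemma:record}, the record of $(D',q')$ is strictly larger
than that of $(D,q)$. In each degree, the matrix of coefficients of the
monomials $\zz^{D'}q'$ in the polynomials $f_Dq$ is therefore
unitriangular. The inequality follows from Lemma~\ref{lemma:cone}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Syzygy theorem}\label{sec:thm}

\begin{thm}\label{thm:main}
Let $\kk$ be any field, $w\in S_n$, and $\Theta\subseteq[n]$. Put
$J=J_{w,\Theta}$ and $d=\sum_{j\in\Theta}|C_j(w)|$. Then $J$ has a
linear minimal free resolution over $R$; that is, $\Tor_r^R(J,\kk)$ is
concentrated in total degree $d+r$. Moreover,
\[
  H\bigl(\Tor_r^R(J,\kk)\bigr)
  \;=\;(-1)^r\cdot\bigl(\text{the component of $\GG_{w,\Theta}$ of
  degree $d+r$}\bigr).
\]
\end{thm}

\begin{proof}
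We first show that
\begin{equation}\label{eq:hilbert}
  H(J)=\GG_{w,\Theta}H(R).
\end{equation}
For $w=w_0$, the ideal is principal, generated by
$\prod_{j\in\Theta}z_{11}\cdots z_{n-j,n-j}$, so \eqref{eq:hilbert}
holds by Proposition~\ref{prop:recursion}. Over $\QQ$ it follows for
all $w$ by descending induction on length, using
Propositions~\ref{prop:upper} and~\ref{prop:lower}. Each graded piece
of $J$ is spanned by a fixed set of polynomials with integer
coefficients, so its dimension over $\kk$ is at most its dimension over
$\QQ$. Proposition~\ref{prop:lower} supplies the opposite inequality.
This proves \eqref{eq:hilbert}, and shows that the polynomials $f_Dq$
form a basis of $J$.

Now compute $\Tor^R(J,\kk)$ as the homology of the Koszul complex
$J\otimes\bigwedge R_1$, where $R_1$ is the span of the variables. Fix
a total order on the variables. For a set $T$ of variables, write $e_T$
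for their wedge product and $\zz^T$ for their ordinary product. The
differential is
\[
  \delta(g\otimes e_T)=\sum_{z'\in T}\pm\,z'g\otimes e_{T\setminus z'} .
\]
The complex has the basis $f_Dq\otimes e_T$, indexed by triples
$(D,q,T)$, where $q$ is a monomial in the free variables of $D$ and $T$
is any set of variables.

Call a triple \textbf{critical} if no free variable of $D$ divides
$q\zz^T$. This means that $q=1$ and that $T$ consists of bound
variables. For any other triple, let its \textbf{pivot} be the first
free variable $z$ of $D$ that divides $q\zz^T$. Call the triple
\textbf{upper} if $z\in T$, and \textbf{lower} if $z\notin T$. The map
\[
  (D,q,T)\longmapsto(D,\;q/z,\;T\cup z)
\]
is a bijection from lower triples to upper triples. It preserves the
multidegree and raises the homological degree $|T|$ by one.

We claim that the boundaries
\begin{equation}\label{eq:boundary}
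  \delta\bigl(f_D\,(q/z)\otimes e_{T\cup z}\bigr),
\end{equation}
one for each lower triple $(D,q,T)$ with pivot $z$, are linearly
independent. Attach to a lower triple the record
$\rec(D,\zz^Dq\zz^T)$. The coefficient of $\zz^Dq\otimes e_T$ in
\eqref{eq:boundary} is $\pm1$. Suppose that $(D',q',T')$ is any lower
triple for which $\zz^{D'}q'\otimes e_{T'}$ occurs in
\eqref{eq:boundary}. Then
\[
  \zz^{D'}q'=M\,(q/z)\,z'
  \qquad\text{and}\qquad
  T'=(T\cup z)\setminus z'
\]
for some $z'\in T\cup z$ and the monomial $M$ of some labeling of $D$.
So a multiple of $M$ lies in $\cone(D')$, and
$\zz^{D'}q'\zz^{T'}=Mq\zz^T$. Lemma~\ref{lemma:record}, applied with
the monomial $q\zz^T$, says that the record of $(D',q',T')$ is at least
that of $(D,q,T)$.

If the records are equal, then $D'=D$ and $M=\zz^D$, so that
$q'\zz^{T'}=q\zz^T$. The two triples then have the same pivot $z$.
Since $(D',q',T')$ is lower, $z\notin T'$. This forces $z'=z$, and the
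triples coincide. The matrix of coefficients is therefore triangular,
with diagonal entries $\pm1$, and the claim follows.

Fix a multidegree, and let $l_r$, $u_r$, and $c_r$ count its lower,
upper, and critical triples with $|T|=r$. By the claim, the
differential into homological degree $r$ has rank at least $l_r$, and
the differential out of it has rank at least $l_{r-1}=u_r$. The
homology in degree $r$ thus has dimension at most
$(l_r+u_r+c_r)-l_r-u_r=c_r$. Every critical triple with $|T|=r$ has
total degree $d+r$, so the resolution is linear.

Finally, \eqref{eq:hilbert} gives
$\sum_r(-1)^rH(\Tor_r^R(J,\kk))=\GG_{w,\Theta}$. The terms on the left
have distinct total degrees, so the formula for each of them follows.
\end{proof}

\begin{cor}\label{cor:groth}
For every $w\in S_n$ and $\mu\in\NN^n$, the coefficient of $\xx^\mu$ in
the Grothendieck polynomial $\GG_w$ is
\[
  (-1)^r\dim\Tor_r^R(J_w,\kk)_\mu,
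  \qquad\text{where } r=|\mu|-\length(w).
\]
Up to sign, the homogeneous components of $\GG_w$ are the characters of
the $B$-modules $\Tor_r^R(J_w,\kk)^*$.
\end{cor}

\begin{proof}
Combine Theorem~\ref{thm:main} with Proposition~\ref{prop:recursion}.
The group $B$ acts on $\Tor$ because it stabilizes $J_w$. The dual
appears because $z_{ia}$ is a coordinate function, on which the
diagonal torus acts by $x_i^{-1}$.
\end{proof}

\begin{cor}\label{cor:lascoux}
For $\alpha\in\NN^n$, the ideal
$J^\alpha=\prod_{k\ge1}I_{\{a\,\mid\,\alpha_a\ge k\}}$ has a linear
resolution, and $H(\Tor_r^R(J^\alpha,\kk))$ is $(-1)^r$ times the
component of the Lascoux polynomial $\LL_\alpha$ of degree
$|\alpha|+r$.
\end{cor}

\begin{proof}
Let $m=\max_a\alpha_a$. Form a word by writing $n+1,\ldots,n+m$ in
increasing order and inserting each $a\in[n]$ so that exactly
$\alpha_a$ of these letters are to its left. Letters inserted in the
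same gap are placed in decreasing order. Let $v\in S_{n+m}$ be the
permutation whose inverse is this word, and let
$\Theta=\{v(n+1),\ldots,v(n+m)\}$. Then
$C_{v(n+k)}(v)=\{a\in[n]\mid\alpha_a\ge k\}$. So $J_{v,\Theta}$ is the
extension of $J^\alpha$ to a larger polynomial ring, and
Theorem~\ref{thm:main} applies to $J^\alpha$.

It remains to see that $H(J^\alpha)/H(R)=\LL_\alpha$. If $\alpha$ is
weakly decreasing, then $J^\alpha$ is generated by
$\prod_a z_{aa}^{\alpha_a}$. Otherwise the first ascent $i$ of $\alpha$
is also the first ascent of $v$. We have $v(i)\notin\Theta$, and
$J_{vs_i,\Theta}$ is the extension of $J^{s_i\alpha}$. By
Proposition~\ref{prop:recursion} and \eqref{eq:hilbert},
\[
  H(J^\alpha)/H(R)=\opi_i\bigl(H(J^{s_i\alpha})/H(R)\bigr).
\]
Induction on the number of pairs $a<b$ with $\alpha_a<\alpha_b$
completes the proof.
\end{proof}

The lowest degree part of $J^\alpha$ is the dual of the Demazure module
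with extremal weight $\alpha$; see \cite{Mag}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Grothendieck modules}\label{sec:modules}

A Schubert module is generated by a single vector under the Lie algebra
$\bb$ of upper triangular matrices. The modules in
Corollary~\ref{cor:groth} can be assembled so that the same is true for
the whole Grothendieck polynomial. Let $\widetilde\bb$ be the Lie
superalgebra whose even part is $\bb$ and whose odd part is a second
copy of $\bb$. The even part acts on the odd part by left
multiplication, and the bracket of two odd elements is zero.

\begin{cor}\label{cor:cyclic}
In characteristic zero, $\bigoplus_r\Tor_r^R(J_w,\kk)^*$ is a cyclic
$\widetilde\bb$-module with supercharacter $\GG_w$. It is generated by
the cyclic vector of the Schubert module.
\end{cor}

\begin{proof}
Let $W$ be the degree $d$ part of $J_w$. By linearity, $\Tor_r$ is the
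space of Koszul cycles in $W\otimes\bigwedge^rR_1$; there are no
boundaries in this degree. Contraction by an element of $R_1^*=\bb$
anticommutes with the Koszul differential, so it preserves cycles.
Dualizing exhibits $\bigoplus_r\Tor_r^*$ as a quotient of the induced
$\widetilde\bb$-module $\bigwedge\bb\otimes W^*$. The space $W^*$ is
spanned by the evaluations at points of $B$, so evaluation at the
identity matrix generates it as a $\bb$-module.
\end{proof}

Recall that the stable Grothendieck polynomial in $m$ variables is
$G_w(x_1,\ldots,x_m)=\GG_{1^m\times w}(x_1,\ldots,x_m,0,\ldots,0)$,
where $1^m\times w$ fixes $[m]$ pointwise and sends $m+a$ to $m+w(a)$
\cite{FK}.

\begin{cor}\label{cor:stable}
Define $J_w$ using a fully generic $m\times n$ matrix in place of $Z$.
This ideal has a linear resolution. The $\GL_m$-character of
$\Tor_r(J_w,\kk)^*$ is $(-1)^r$ times the component of
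$G_w(x_1,\ldots,x_m)$ of degree $\length(w)+r$.
\end{cor}

\begin{proof}
The nonempty Rothe columns of $1^m\times w$ are those of $w$, shifted
by $m$. In multidegrees supported on $[m]$, the Koszul complex of
$J_{1^m\times w}$ involves only the first $m$ rows of $Z$. There it
coincides with the Koszul complex of the ideal in the statement,
extended by the unused variables $z_{ia}$ with $a\le m$. Now apply
Theorem~\ref{thm:main}.
\end{proof}

For a Grassmannian permutation of shape $\lambda$, the Rothe columns
are nested, and their sizes are the column lengths of $\lambda$. The
ideals in Corollary~\ref{cor:stable} are then those of \cite{BBC}, up
to transposition. For rectangular $\lambda$ they are the powers of
ideals of maximal minors \cite{ABW}. In characteristic zero, Lenart's
Schur expansion of $G_\lambda$ \cite{Len} therefore lists the
irreducible representations in their minimal resolutions.

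\begin{remark}
The projective dimension of $J_w$ is $\deg\GG_w-\length(w)$. Pechenik,
Speyer, and Weigandt \cite{PSW} give a combinatorial formula for this
number, which is also the Castelnuovo--Mumford regularity of the
coordinate ring of the matrix Schubert variety of $w$.
\end{remark}

\begin{prop}\label{prop:closed}
In characteristic zero, every $J_{w,\Theta}$ is integrally closed.
\end{prop}

\begin{proof}
The ideal for $w_0$ is principal. In the notation of
Proposition~\ref{prop:upper}, assume that $J_{w,\Theta}$ is integrally
closed. Then so is $\oA$, by \eqref{eq:factor}. Let $A^+$ be the
intersection of all $\GL_2$-translates of the preimage of $\oA$ in $S$.
This ideal is integrally closed, graded, and $\GL_2$-stable. It
contains $A$, and its image is $\oA$. Lemma~\ref{lemma:gl2} gives
$H(A^+)\le\partial_i(x_iH(\oA))$. The right side equals $H(A)$, because
equality holds in Proposition~\ref{prop:upper} by \eqref{eq:hilbert}.
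Hence $A=A^+$, and $J_{v,\Theta}$ is integrally closed by
\eqref{eq:factor}.
\end{proof}

Our method does not reach every diagram for which a character formula
in lowest degree is known. Call a sequence $C_1,\ldots,C_m$ of subsets
of $[n]$ \textbf{northwest} if $a\in C_j$ whenever $a\in C_k$ for some
$k>j$ and $b\in C_j$ for some $b>a$. Subsets of the Rothe columns of a
permutation are northwest, and they remain so when columns are
repeated.

\begin{question}
Does $I_{C_1}\cdots I_{C_m}$ have a linear resolution for every
northwest sequence?
\end{question}

A positive answer would show that all powers of $J_w$ have linear
resolutions. Corollary~\ref{cor:lascoux} settles the case of nested
sets. In general we do not know a substitute for the sortings of
Section~\ref{sec:sort}.

\end{document}
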